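\documentclass[11pt]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb,algorithmic}
\usepackage[boxed]{algorithm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{An Incremental Exact Minimum Cut Algorithm for Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of maintaining the exact minimum cut of a graph under edge insertions. Goranci, Henzinger, and Thorup solved it in polylogarithmic amortized time for simple unweighted graphs. For weighted graphs, known algorithms with sublinear update time either approximate the minimum cut or require it to be small. We give a randomized algorithm that maintains the exact minimum cut of a graph with polynomially bounded weights in $O(\log^5 n)$ amortized time per insertion, against an adaptive adversary. Under the online matrix-vector conjecture, no such bound is possible in the worst case or in the presence of deletions.
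\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices and positive edge weights. A cut is a partition of $V$ into two non-empty sides, and its weight is the total weight of the edges between the sides. We write $\lambda$ for the least weight of a cut. In a static graph, $\lambda$ can be found in nearly linear time \cite{Karger00,HLRW24}. In the \emph{incremental} problem the edges arrive one at a time, and $\lambda$ has to be reported after each arrival.

For unweighted graphs, Henzinger \cite{Henzinger97} gave an exact incremental algorithm with $O(\lambda\log n)$ amortized update time, as well as approximation algorithms with polylogarithmic update time. Goranci, Henzinger, and Thorup \cite{GHT18} removed the dependence on $\lambda$ and obtained $O(\log^3 n(\log\log n)^2)$ deterministic amortized time, partially answering a question of Thorup \cite{Thorup07}. Their algorithm rests on the sparsifier of Kawarabayashi and Thorup \cite{KT19}, which needs the graph to be simple and unweighted. The same restriction applies to the sublinear algorithms that handle deletions for every $\lambda$ \cite{GHNSTW23,dVC25,KK26}, where the update time is now $\tilde O(n^{12/13})$ \cite{KK26}. Another line of work, also allowing deletions, assumes that $\lambda$ is small. Thorup \cite{Thorup07} obtained $\tilde O(\sqrt n)$ time for polylogarithmic $\lambda$. El-Hayek, Henzinger, and Li \cite{EHL25} obtained $n^{o(1)}$ time for $\lambda\le 2^{\log^{3/4-c}n}$, for any constant $c>0$, and the range has recently been extended to all $\lambda=n^{o(1)}$ \cite{Low26}. For weighted graphs with large $\lambda$, these algorithms give $(1+\epsilon)$-approximations by sampling.

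To our knowledge, this has left open whether the exact minimum cut of a weighted graph can be maintained under insertions in polylogarithmic, or even $o(n)$, amortized time. We show that it can.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that processes $m=n^{O(1)}$ insertions of edges with weights in $\{1,\ldots,W\}$, $W=n^{O(1)}$, into an initially edgeless graph on $n$ vertices, in total time $O(n+m\log^5 n)$. After each insertion it outputs $\lambda$ and holds a minimum cut, for which the side of any vertex can be reported in $O(\log n)$ time. The guarantees hold with high probability, even if the adversary sees all random choices made so far.
\end{theorem}

We follow the plan of Su's distributed approximation scheme \cite{Su14}, which builds on Karger \cite{Karger99,Karger00} and Thorup \cite{Thorup07}. Su samples the graph down to connectivity $O(\log n)$, packs trees greedily, and tests all cuts induced by a tree $T$ at once by adding a random subgraph to $T$. We take the same three steps, but we record the \emph{parity} with which the random subgraph crosses each induced cut. The parities tell us which edges of $T$ to double to obtain an Eulerian graph. With constant probability, a given near-minimum cut is an arc in the cyclic order of an Euler tour. Hence $O(\log n)$ cyclic orders capture every cut that can become minimum before $\lambda$ grows by a constant factor. We then show that the lightest arc of a fixed cyclic order can be maintained exactly in polylogarithmic time. The weights of the arcs form a Monge matrix, and its minimum is determined by $O(n\log n)$ submatrices, of which one insertion disturbs only $O(\log^2 n)$.

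Several ingredients have appeared before. Keeping a tree packing while the graph changes a little is used by Chekuri and Quanrud \cite{CQ17} to find approximate minimum cuts under weight increases, and by Kenneth-Mordoch and Krauthgamer \cite{KK26} for simple graphs. Making a tour from a tree by correcting parities goes back to Christofides \cite{Christofides76} and Wolsey \cite{Wolsey80}, and circular representations of near-minimum cuts to Bencz\'ur \cite{Benczur95}. The Monge property is used in the static minimum cut algorithms of \cite{MN20,GMW21}. Storing one crossover point at each node of a binary tree is familiar from dynamic convex hulls \cite{OvL81} and from range queries in static Monge matrices \cite{KMNS17}. The steps that we believe to be new are the sampled parity correction (Lemma~\ref{lem:parity}) and the dynamic structure for the lightest arc (Lemma~\ref{lem:arcs}).

\section{Incremental Minimum Cut}

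Let $n\ge2$. Parallel edges are allowed, so an insertion can also raise the weight between two vertices. We identify a cut with the set of edges that cross it, and we write $w(X)$ for the total weight of an edge set $X$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $O(n^{-d})$, where the constant $d$ can be chosen as large as we like.

Removing an edge $e$ from a spanning tree $T$ leaves two components. The cut between them is \emph{induced} by $T$, and is denoted by $C(T,e)$. A sequence of spanning trees of an unweighted multigraph is a \emph{greedy tree packing} if each tree is a minimum spanning tree when every edge costs the number of earlier trees that use it. A cut is an \emph{arc} of a cyclic order of $V$ if each of its sides is consecutive in that order. We need two known results.

\begin{lemma}[Karger \cite{Karger99}]\label{lem:sampling}
Let an unweighted multigraph on $n$ vertices have minimum cut $\lambda\ge1$, and let $0<\epsilon<1$. Keep each edge independently with probability $p=\min\{1,c\ln n/(\epsilon^2\lambda)\}$, where $c$ is a sufficiently large constant. Then w.h.p.\ every cut $C$ keeps between $(1-\epsilon)p|C|$ and $(1+\epsilon)p|C|$ edges.
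\end{lemma}

\begin{lemma}[Thorup \cite{Thorup07}]\label{lem:packing}
Let an unweighted multigraph have $m'$ edges and minimum cut $\lambda'\ge1$, and let $0<\epsilon<1$. In a greedy tree packing with more than $6\lambda'\ln m'/\epsilon^2$ trees, each edge lies in at most a $(2+\epsilon)/\lambda'$ fraction of the trees.
\end{lemma}

\begin{remark}
Thorup states that this fraction is within $\epsilon/\lambda'$ of the ideal load of the edge. Ideal loads are at most $2/\lambda'$, which gives the form above. See also \cite[Section 1.1]{dVC25}.
\end{remark}

Algorithm~\ref{alg:main} works in phases and uses two subroutines. Orders($G,\lambda_0$) takes a connected graph and its minimum cut weight $\lambda_0$. It returns $O(\log n)$ cyclic orders such that w.h.p.\ every cut of weight at most $\frac54\lambda_0$ is an arc of one of them. Arcs($\pi$) is a deterministic data structure that maintains a lightest arc of the cyclic order $\pi$, and its weight, while edges are inserted.

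\begin{algorithm}[H]
\caption{Inserting an edge $e$}\label{alg:main}
\begin{algorithmic}[1]
\STATE Add $e$ to $G$.
\STATE If $G$ is disconnected, output $0$, hold the cut around one component, and stop.
\IF{a phase is in progress}
\STATE Insert $e$ into Arcs($\pi$) for each $\pi\in\Pi$.
\STATE Let $\mu$ be the least weight reported by these structures.
\STATE If $\mu\le\frac54\lambda_0$, output $\mu$, hold an arc of that weight, and stop.
\ENDIF
\STATE (A new phase begins.) Compute the minimum cut weight $\lambda_0$ of $G$ by Karger's algorithm \cite{Karger00}.
\STATE $\Pi\leftarrow$ Orders($G,\lambda_0$).
\STATE Build Arcs($\pi$) for each $\pi\in\Pi$, discarding the old structures.
\STATE Output $\lambda_0$ and hold a lightest arc among the new structures.
\end{algorithmic}
\end{algorithm}

Call a phase \emph{good} if $\lambda_0$ is computed correctly and Orders meets its guarantee. This event depends only on the graph at the start of the phase and on fresh random choices. So it holds w.h.p.\ whatever the adversary has seen, and later insertions cannot affect it. There are at most $m$ phases, so w.h.p.\ all of them are good.

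Consider any moment of a good phase, and let $C^*$ be a minimum cut of the current graph. Since $\mu$ is the weight of a cut, $\mu\ge\lambda$. Suppose that $\lambda\le\frac54\lambda_0$. Weights of cuts never decrease, so $C^*$ had weight at most $\frac54\lambda_0$ when the phase began. It is therefore an arc of an order in $\Pi$, and $\mu=\lambda$. If instead $\lambda>\frac54\lambda_0$, then $\mu>\frac54\lambda_0$ and a new phase begins. Thus every answer is correct, and $\lambda_0$ grows by a factor of more than $5/4$ from each phase to the next.

\subsection{Sampling the Cyclic Orders}

In this subsection $G$ is a fixed connected graph with at most $m$ edges and minimum cut weight $\lambda$. A cut is \emph{small} if its weight is at most $\frac54\lambda$. The sum of edge sets is their union as a multigraph.

\begin{algorithm}[H]
\caption{Orders($G,\lambda$). Here $\epsilon=1/50$, and $p$ is as in Lemma~\ref{lem:sampling}.}\label{alg:orders}
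\begin{algorithmic}[1]
\STATE Replace each edge $e$ by $\min\{w(e),2\lambda\}$ unit edges. Keep each of them with probability $p$, and call the result $H$.
\STATE Compute a greedy tree packing $\mathcal T$ of $H$ with $1+\lceil 6(1+\epsilon)p\lambda\ln|E(H)|/\epsilon^2\rceil$ trees.\label{line:pack}
\FOR{$\lceil126(d+2)\ln n\rceil$ independent rounds}
\STATE Choose $T\in\mathcal T$ uniformly at random, and view it as a spanning tree of $G$.
\STATE Form $R$ by including each edge $e$ of $G$ independently with probability $p_e=\min\{\frac12,\frac{w(e)}{4\lambda}\}$.\label{line:R}
\STATE Let $D$ be the set of edges $e\in T$ for which $|R\cap C(T,e)|$ is even.
\STATE Find an Euler tour of $T+R+D$. Output the vertices in order of first appearance, as a cyclic order.\label{line:tour}
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:parity}
Fix a spanning tree $T$. The multigraph $T+R+D$ is always Eulerian. If $T$ crosses a small cut $C$ at most twice, then $C$ is an arc of the order in Line~\ref{line:tour} with probability at least $1/18$.
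\end{lemma}

\begin{proof}
An edge belongs to a cut if and only if the path in $T$ between its endpoints crosses the cut an odd number of times. Hence every cut $C$ is the symmetric difference of the cuts $C(T,e)$ over $e\in T\cap C$. The multigraph $T+R+D$ crosses $C(T,e)$ exactly $1+|R\cap C(T,e)|$ times if $e\notin D$, and once more if $e\in D$. By the choice of $D$, this number is even. So every cut is crossed an even number of times, and in particular all degrees are even. The multigraph contains $T$, so it is connected and has an Euler tour.

If the tour crosses $C$ exactly twice, then it visits each side during one stretch of the closed walk, and $C$ is an arc of the resulting order. We bound the probability of this from below. By the union bound,
\[
\Pr(R\cap C=\emptyset)\ \ge\ 1-\frac{w(C)}{4\lambda}\ \ge\ \frac{11}{16}.
\]

Suppose first that $T\cap C=\{e\}$, so that $C=C(T,e)$. If $R\cap C=\emptyset$, then $e\in D$, and the two copies of $e$ are the only edges of the tour that cross $C$.

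Now suppose that $T\cap C=\{e,f\}$, and let $X=C(T,e)\cap C(T,f)$. The cut $C$ is the symmetric difference of these two induced cuts. Hence $X$ is disjoint from $C$, and
\[
w(X)=\frac{w(C(T,e))+w(C(T,f))-w(C)}{2}\ \ge\ \frac{2\lambda-\frac54\lambda}{2}=\frac38\lambda .
\]
If $R\cap C=\emptyset$ and $|R\cap X|$ is odd, then $R$ crosses both induced cuts an odd number of times. In that case $e,f\notin D$, and the tour crosses $C$ only at $e$ and $f$. We have
\[
\Pr(|R\cap X|\text{ is odd})=\frac12\Big(1-\prod_{g\in X}(1-2p_g)\Big)\ \ge\ \frac{1-\exp(-3/16)}{2}\ >\ 0.085,
\]
because either some $p_g$ equals $1/2$, or $\sum_{g\in X}2p_g=w(X)/(2\lambda)\ge3/16$. The two events concern disjoint sets of edges, so both occur with probability more than $\frac{11}{16}\cdot0.085>\frac1{18}$.
\end{proof}

\begin{lemma}\label{lem:orders}
W.h.p., Orders($G,\lambda$) takes $O(m\log^4 n)$ time, and every small cut is an arc of one of the orders it returns.
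\end{lemma}

\begin{proof}
Lowering weights to $2\lambda$ changes neither $\lambda$ nor the weight of a small cut. Assume that the event of Lemma~\ref{lem:sampling} holds. Then the minimum cut $\lambda'$ of $H$ lies between $(1-\epsilon)p\lambda$ and $(1+\epsilon)p\lambda$, so Line~\ref{line:pack} packs enough trees for Lemma~\ref{lem:packing}. A small cut has at most $\frac54(1+\epsilon)p\lambda$ edges in $H$. The average number of times that a tree of $\mathcal T$ crosses it is therefore at most
\[
\frac54(1+\epsilon)p\lambda\cdot\frac{2+\epsilon}{(1-\epsilon)p\lambda}<2.7 .
\]
Every tree crosses it at least once. If a fraction $q$ of the trees cross it at most twice, then $q+3(1-q)<2.7$, and so $q>1/7$. By Lemma~\ref{lem:parity}, each round makes this cut an arc with probability at least $1/126$.

A cyclic order has $\binom n2$ arcs. Taking the expected number of small arcs in one round shows that there are at most $126\binom n2$ small cuts. Each of them is missed by all rounds with probability at most $n^{-(d+2)}$, and the union bound gives the second claim.

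Since $p\lambda=O(\log n)$, the graph $H$ has $O(m\log n)$ edges w.h.p. We generate it in $O(m\log^2 n)$ time by drawing the geometrically distributed distances between consecutive kept unit edges. The packing consists of $O(\log^2 n)$ minimum spanning trees, each found in $O(m\log^2 n)$ time. Finally, $|R\cap C(T,e)|$ has the same parity as the sum of the $R$-degrees on one side of $C(T,e)$. So one pass over $T$ determines $D$, and a round takes $O(m)$ time.
\end{proof}

\subsection{Computing the Lightest Arc}

Fix a cyclic order $\pi=(v_1,\ldots,v_n)$ and put $v_0=v_n$. For $0\le i<n$, \emph{gap} $i$ is the position between $v_i$ and $v_{i+1}$. For gaps $i<j$, let $M(i,j)=M(j,i)$ be the weight of the cut with side $\{v_{i+1},\ldots,v_j\}$. Our task is to maintain the minimum of $M$ over pairs of distinct gaps.

An edge $v_av_b$ with $1\le a<b\le n$ \emph{encloses} the gaps $a,\ldots,b-1$. It contributes to $M(i,j)$ if and only if it encloses exactly one of $i$ and $j$. Regard the edge as a weighted point $(a,b)$. For $i<j$, the value $M(i,j)$ is then the weight of the points in the two rectangles $(i,j]\times(j,n]$ and $[1,i]\times(i,j]$. We keep the points in a two-level segment tree over $[1,n]^2$, whose nodes are created when first needed. This lets us add an edge, or evaluate an entry of $M$, in $O(\log^2 n)$ time.

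We next arrange the gaps in a balanced binary tree of \emph{blocks}. The root is $\{0,\ldots,n-1\}$, and a block $I$ with more than one gap has as children its left half $I_0$ and its right half $I_1$. For a gap $j\notin I$, let $\phi_I(j)=\min_{i\in I}M(i,j)$. If $|I|>1$, define
\[
N(I)=\{j\notin I:\ \phi_{I_1}(j)\le\phi_{I_0}(j)\}.
\]
The \emph{outer list} of $I$ is the sequence $\max I+1,\ldots,n-1,0,\ldots,\min I-1$ of the gaps outside $I$.

\begin{lemma}\label{lem:prefix}
$N(I)$ is a prefix of the outer list of $I$.
\end{lemma}

\begin{proof}
Let $j$ come before $j'$ in the outer list, and let $j'\in N(I)$. Choose $i\in I_0$ with $M(i,j)=\phi_{I_0}(j)$, and $i'\in I_1$ with $M(i',j')=\phi_{I_1}(j')$. The gaps $i,i',j,j'$ occur in this cyclic order. Let $A$ be the set of vertices between $i$ and $i'$, and $B$ the set between $j$ and $j'$. Counting the contribution of each edge shows that
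\[
M(i,j)+M(i',j')-M(i',j)-M(i,j')
\]
is twice the weight of the edges between $A$ and $B$, which is non-negative. Hence
\[
\phi_{I_0}(j)+\phi_{I_1}(j')\ \ge\ M(i',j)+M(i,j')\ \ge\ \phi_{I_1}(j)+\phi_{I_0}(j').
\]
As $\phi_{I_1}(j')\le\phi_{I_0}(j')$, we get $\phi_{I_0}(j)\ge\phi_{I_1}(j)$, that is, $j\in N(I)$.
\end{proof}

Let $I$ and $J$ be disjoint blocks. We say that $I$ \emph{splits} $J$ if $|I|>1$ and $J$ has gaps both inside and outside $N(I)$. The block $J$ is a consecutive part of the outer list of $I$. So, given $|N(I)|$, we can decide in constant time whether $J$ is contained in $N(I)$, disjoint from it, or split. A split block contains the last gap of $N(I)$ and the next gap of the outer list. Consequently,
\begin{equation}\label{eq:one}
\text{a block splits at most one block of each depth,}
\end{equation}
and the blocks that it splits can be listed in $O(\log n)$ time by walking down from the root.

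Call a pair of disjoint blocks \emph{tangled} if each of them splits the other. By (\ref{eq:one}), a block belongs to only $O(\log n)$ tangled pairs. The structure Arcs($\pi$) stores the following.
\begin{enumerate}
\item[(a)] For each block $I$ with $|I|>1$, the number $|N(I)|$.
\item[(b)] For each tangled pair $\{I,J\}$, a pair of gaps that minimizes $M$ over $I\times J$. We do not store its weight. The entry is kept with the left one of the two blocks, in an array indexed by the depth of the other. By (\ref{eq:one}), different tangled pairs use different slots.
\item[(c)] For each block $K$ with $|K|>1$, the minimum of $M$ over pairs of distinct gaps of $K$, and a pair that attains it.
\end{enumerate}
Item (c) at the root is the lightest arc. Items (a) and (b) let us minimize over any two disjoint blocks without branching.

\begin{algorithm}[H]
\caption{Best($I,J$), for disjoint blocks $I$ and $J$}\label{alg:best}
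\begin{algorithmic}[1]
\STATE If $|I|=|J|=1$, return the two gaps.
\STATE If $|I|>1$ and $I$ does not split $J$: return Best($I_1,J$) if $J\subseteq N(I)$, and Best($I_0,J$) otherwise.\label{line:I}
\STATE If $|J|>1$ and $J$ does not split $I$: return Best($I,J_1$) if $I\subseteq N(J)$, and Best($I,J_0$) otherwise.\label{line:J}
\STATE Return the pair stored for $\{I,J\}$ in (b).\label{line:stored}
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:best}
Suppose that (a) is correct for all blocks contained in $I$ or $J$, and that (b) is correct for all tangled pairs $\{I',J'\}$ with $I'\subseteq I$ and $J'\subseteq J$. Then Best($I,J$) returns a minimizer of $M$ over $I\times J$ in $O(\log n)$ time. If $|J|=1$, it does not use (b).
\end{lemma}

\begin{proof}
If $J\subseteq N(I)$, then for every $j\in J$ the minimum of $M(i,j)$ over $i\in I$ is attained in $I_1$. If $J$ is disjoint from $N(I)$, it is attained in $I_0$. So Line~\ref{line:I} preserves the minimum, and by symmetry so does Line~\ref{line:J}.

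Suppose that Line~\ref{line:stored} is reached. One of the blocks, say $I$, has more than one gap. Then $I$ splits $J$, so $|J|>1$, and then $J$ splits $I$ too. Thus the pair is tangled and its entry is correct. This argument also shows that the line is never reached when one block is a singleton. Each call takes constant time and makes at most one recursive call, in which one block is a level deeper.
\end{proof}

\begin{lemma}\label{lem:arcs}
For a graph with $m$ edges, Arcs($\pi$) can be built in $O(m\log^2 n+n\log^3 n)$ time. An edge can then be inserted in $O(\log^4 n)$ worst-case time.
\end{lemma}

\begin{proof}
We first describe how to \emph{refresh} a set $\mathcal B$ of non-singleton blocks. We assume that the segment tree is up to date, that (a) and (c) are correct for the blocks outside $\mathcal B$, and that (b) is correct for the tangled pairs with both blocks outside $\mathcal B$. There are three passes.

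The first pass visits the blocks $I\in\mathcal B$, deepest first, and finds $|N(I)|$ by binary search in the outer list. This is valid by Lemma~\ref{lem:prefix}. To test whether $j\in N(I)$, we call Best($I_0,\{j\}$) and Best($I_1,\{j\}$), and evaluate $M$ at the two results. The calls use only (a), and only at proper descendants of $I$, where it is already correct. The pass takes $O(\log^3 n)$ time per block.

The second pass lists the $O(|\mathcal B|\log n)$ tangled pairs that have a block in $\mathcal B$, and visits them in decreasing order of the sum of their two depths. For a pair $\{I,J\}$ it evaluates $M$ at Best($I_0,J$) and at Best($I_1,J$), and stores the better result. These calls use (b) only for tangled pairs with a larger sum of depths, which are already correct. Entries of pairs that have ceased to be tangled need not be erased, because Best never asks for them. The pass takes $O(\log^2 n)$ time per pair.

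The third pass visits the blocks $K\in\mathcal B$, deepest first. Two distinct gaps of $K$ lie both in $K_0$, both in $K_1$, or one in each. So (c) for $K$ is the best of (c) for its non-singleton children and the result of Best($K_0,K_1$).

Altogether, a refresh makes all stored information correct in $O(|\mathcal B|\log^3 n)$ time. To build the structure, we put the edges into the segment tree and refresh all $n-1$ non-singleton blocks.

Now let an edge $v_av_b$ with $a<b$ be inserted, and add it to the segment tree. Call a block \emph{touched} if the new edge encloses some but not all of its gaps. Such a block contains both $a-1$ and $a$, or both $b-1$ and $b$. Hence there are $O(\log n)$ touched blocks. We claim that it suffices to refresh them.

Let $I$ be an untouched block with $|I|>1$. For each fixed $j\notin I$, the entry $M(i,j)$ increases by the same amount for all $i\in I$. So $\phi_{I_0}(j)-\phi_{I_1}(j)$ does not change, and neither does $N(I)$. The entries of $M$ with both gaps in $I$ do not change at all. Thus (a) and (c) remain correct for $I$. Next, let $I$ and $J$ be disjoint and both untouched. Whether they are tangled depends only on $N(I)$ and $N(J)$, so it is the same as before. All entries of $M$ in $I\times J$ increase by the same amount, so a stored minimizer remains a minimizer. These are the assumptions of the refresh, which therefore completes the insertion in $O(\log^4 n)$ time.
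\end{proof}

\subsection{Running Time}

We now finish the proof of Theorem~\ref{thm:main}. While $G$ is disconnected, a union-find structure handles each insertion and each query in $O(\log n)$ time, after $O(n)$ time for initialization. Once $G$ is connected we have $m\ge n-1$. From then on the cut that we hold is a pair of gaps in a known order, so the side of a vertex is found by comparing its position with the two gaps.

W.h.p.\ all phases are good. Then $\lambda_0$ starts at $1$ or more, never exceeds $mW$, and grows by a factor of more than $5/4$ per phase. So there are $O(\log(mW))=O(\log n)$ phases. At the start of a phase, Karger's algorithm takes $O(m\log^3 n)$ time \cite{Karger00}, and Orders takes $O(m\log^4 n)$ time by Lemma~\ref{lem:orders}. Building the $O(\log n)$ structures takes $O(m\log^3 n+n\log^4 n)$ time by Lemma~\ref{lem:arcs}. Apart from this, an insertion costs $O(\log^4 n)$ in each of the $O(\log n)$ structures. The total is
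\[
O(n)+O(\log n)\cdot O(m\log^4 n)+m\cdot O(\log^5 n)=O(n+m\log^5 n),
\]
as claimed.

\begin{remark}
If arithmetic on weights has unit cost, then $W$ affects only the number of phases. For arbitrary $W$, the amortized time is $O(\log^4 n\cdot\log(nW))$.
\end{remark}

\begin{remark}
Under the online matrix-vector conjecture, the bound cannot be made worst-case and cannot be extended to mixed insertions and deletions. The lower bound with deletions is attributed to Nanongkai and Saranurak in \cite{GHT18}, and one short reduction gives both statements.

Consider a bipartite graph with $n$ vertices on each side. A query gives a subset $X$ of one side and a subset $Y$ of the other, and asks whether an edge joins them. The conjecture implies that, for every constant $\gamma>0$, no algorithm with polynomial preprocessing answers $n$ online queries in $O(n^{3-\gamma})$ total time \cite{HKNS15}. Give the edges unit weight and add two vertices $s$ and $t$. For a query, insert a star centered at $s$ that spans $\{s\}\cup X\cup Y$, and a star centered at $t$ that spans the other vertices, all with weight $n^2+1$. The minimum cut separates the two stars. Its weight is the sum of the original degrees in $X\cup Y$ minus twice the number of edges between $X$ and $Y$, which answers the query. The $2n$ new edges are then removed, either by deleting them or by undoing the memory writes of their insertions. This excludes $O(n^{1-\gamma})$ amortized time with deletions, and $O(n^{1-\gamma})$ worst-case time with insertions alone.
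\end{remark}

Our algorithm is Monte Carlo, and on simple unweighted graphs the deterministic algorithm of \cite{GHT18} remains faster. Lemma~\ref{lem:arcs} is deterministic, so a deterministic version of Theorem~\ref{thm:main} with polylogarithmic update time needs only a nearly linear time construction of polylogarithmically many suitable orders. The proof of that lemma also applies to deletions. However, deletions can create small cuts that are arcs of none of the current orders, and we leave open whether a polylogarithmic bound holds for weighted graphs under deletions alone.

\end{document}
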